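\documentclass{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rk}{rk}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bW}{\mathbf{W}}

\begin{document}

\title{Homotopy critical values and Betti numbers at every scale}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a compact $n$-dimensional Alexandrov space with curvature at least $-1$ and diameter at most $D$ has at most $C(n,D)$ homotopy critical values, counted with multiplicity. For manifolds of nonnegative sectional curvature this answers a question of Plaut and Wilkins. We also extend Gromov's Betti number theorem to the entire Vietoris--Rips filtration: the number of persistence intervals, in all degrees together, whose endpoints have ratio greater than $1+\theta$ is bounded in terms of $n$, $D$ and $\theta$. No lower bound on volume or on scale is assumed. Both results come from a way of shrinking metric balls by maps with Lipschitz constant close to $1$, no matter how collapsed the space is. Sectional curvature cannot be replaced by Ricci curvature: there are $8$-manifolds with positive Ricci curvature, cyclic fundamental group and arbitrarily many homotopy critical values.
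\end{abstract}

\section{Introduction}

Two theorems of Gromov show that a lower curvature bound limits topology even when the volume is arbitrarily small. If $M$ is a closed Riemannian $n$-manifold with sectional curvature $\geq -1$ and diameter $\leq D$, then the number of generators of $\pi_1(M)$ (\cite{G1}) and the sum of the Betti numbers of $M$ (\cite{G2}) are bounded in terms of $n$ and $D$. Neither theorem controls the scales at which topology appears and disappears. For the fundamental group these scales are recorded by the covering spectrum of Sormani--Wei (\cite{SW}) and by the homotopy critical spectrum of Plaut--Wilkins (\cite{PW}). Plaut and Wilkins showed that in a Gromov--Hausdorff precompact class the number of critical values above a fixed $a>0$ is uniformly bounded. Their bound tends to infinity as $a\rightarrow 0$. They asked whether, for nonnegative sectional curvature, the size of the whole spectrum, with multiplicity, is bounded in terms of the dimension alone.

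In this paper we answer that question affirmatively and prove a corresponding theorem for homology in all degrees. We begin with the definitions, which come from \cite{BP} and \cite{PW}.

An \emph{$\varepsilon$-chain} in a compact geodesic space $X$ is a finite sequence of points with consecutive distances less than $\varepsilon$. An \emph{$\varepsilon$-homotopy} inserts or deletes one point at a time, keeping the endpoints fixed and passing only through $\varepsilon$-chains. A closed $\varepsilon$-chain is \emph{$\varepsilon$-null} if it is $\varepsilon$-homotopic to a single point. Two closed $\varepsilon$-chains are \emph{freely $\varepsilon$-homotopic} if they become $\varepsilon$-homotopic after conjugation by suitable $\varepsilon$-chains. The number $\varepsilon$ is a \emph{homotopy critical value} if some closed $\varepsilon$-chain is not $\varepsilon$-null but is $\delta$-null for every $\delta>\varepsilon$. By \cite{PW}, this happens exactly when $X$ contains an \emph{essential $\varepsilon$-circle}, that is, a loop of length $3\varepsilon$ whose fine subdivisions are not $\varepsilon$-null. Such a loop is an embedded closed geodesic. Two essential $\varepsilon$-circles are \emph{equivalent} if, for some choice of orientations, their fine subdivisions are freely $\varepsilon$-homotopic. The \emph{multiplicity} of $\varepsilon$ is the number of equivalence classes.

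Let $\mathcal{A}(n,D)$ be the class of compact Alexandrov spaces of dimension $n\geq 2$, curvature $\geq -1$ and diameter $\leq D$. It contains the manifolds in Gromov's theorems. Throughout, $c$ denotes a constant that depends only on $D$.

\begin{theorem}
\label{main}Every $X\in\mathcal{A}(n,D)$ has at most $(cn)^{35n^2}$ homotopy critical values, counted with multiplicity. In particular, a closed $n$-manifold of nonnegative sectional curvature has at most $(cn)^{35n^2}$ of them, with $c$ an absolute constant.
\end{theorem}

The second statement follows from the first by rescaling to diameter $1$. The covering spectrum is $\frac32$ times the homotopy critical spectrum (\cite{PW2}), so the same bound holds for the number of distinct Sormani--Wei $\delta$-covers of $X$, up to adding one for the trivial cover. Applied to the smallest critical value, the theorem extends the classical bound for the kissing number of a lattice:

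\begin{corollary}
\label{kiss}In a closed manifold belonging to $\mathcal{A}(n,D)$, the shortest non-contractible loops lie in at most $2(cn)^{35n^2}$ free homotopy classes.
\end{corollary}

Gromov's short basis argument bounds the number of scales at which new generators of $\pi_1$ appear \emph{at one basepoint}. The difficulty in Theorem \ref{main} is that short essential circles may be scattered over the space, and moving them to a common basepoint destroys all information about their lengths. This difficulty is real. Kapovitch and Wilking (\cite{KW}) extended the bound on the number of generators to Ricci curvature, but Theorem \ref{main} has no such extension:

\begin{theorem}
\label{ricci}For every $m$ there is a closed $8$-manifold with positive Ricci curvature and finite cyclic fundamental group that has at least $m$ distinct homotopy critical values.
\end{theorem}

We turn to higher degrees. The \emph{Vietoris--Rips complex} $V_r(X)$ has as simplices the finite subsets of $X$ of diameter less than $r$. Its edge paths are the $r$-chains, and its edge homotopies are the $r$-homotopies. For compact $X$ and a field $\mathbb{F}$, the system $r\mapsto H_q(V_r(X);\mathbb{F})$ is a direct sum of interval modules (\cite{LMO}). The intervals are called \emph{bars}. A bar with endpoints $0\leq b<d\leq\infty$ records a homology class that appears at scale $b$ and disappears at scale $d$.

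\begin{theorem}
\label{bars}For all $n$, $D$ and $\theta>0$ there is a number $C(n,D,\theta)$ with the following property. For every $X\in\mathcal{A}(n,D)$ and every field $\mathbb{F}$, the number of bars of $X$ with $d>(1+\theta)b$, summed over all degrees, is at most $C(n,D,\theta)$.
\end{theorem}

For a closed manifold the bars with $b=0$ are counted by the Betti numbers (\cite{H}, \cite{LMO}), so Theorem \ref{bars} contains Gromov's Betti number theorem, although with a much worse constant. The restriction involving $\theta$ cannot be dropped, since even the circle has infinitely many bars (\cite{AA}). A net argument bounds the number of long bars above any fixed scale, and for a finite doubling metric space the size of Sheehy's approximation (\cite{Sh}) gives a bound linear in the number of points. The content of Theorem \ref{bars} is that one bound serves for all scales together. The bars of degree one are related to geodesic circles by work of Virk (\cite{V}). They do not suffice for Theorem \ref{main}, because homology with field coefficients sees only a small quotient of the fundamental group.

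Theorem \ref{main} is deduced from the following statement, and Theorem \ref{bars} from the construction behind it. It says that, up to almost nonexpanding deformations, the small-scale geometry of $X$ is concentrated at boundedly many places and boundedly many scales.

\begin{theorem}
\label{structure}Let $X\in\mathcal{A}(n,D)$ and $0<\theta\leq 1$. There are closed balls $B_1,\dots,B_N$ in $X$, of radii $\rho_i\geq 0$, and a number $K\geq 1$, with
\begin{equation*}
N\leq\left(\frac{cn}{\theta}\right)^{9n^2}\quad\text{and}\quad K\leq\frac{cn^2}{\theta},
\end{equation*}
such that the following holds for every $r\geq 0$. If $S\subset X$ has diameter at most $r$, then the inclusion of $S$ is homotopic, through $(1+\theta)$-Lipschitz maps $S\rightarrow X$, to a map into some $B_i$ with $\rho_i\leq Kr$.
\end{theorem}

The balls do not depend on $r$ or $S$. One consequence is that the lengths of all free homotopy classes can be read off, to any prescribed accuracy, from a bounded number of basepoints.

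\begin{corollary}
\label{base}For $X\in\mathcal{A}(n,D)$ and $\theta>0$ there is a set $P\subset X$, of cardinality bounded in terms of $n$, $D$ and $\theta$, such that every loop of length $L$ is freely homotopic to a loop of length at most $(1+\theta)L$ based at a point of $P$.
\end{corollary}

Our argument follows the plan of \cite{G2}: a ball is compressed until a new direction obstructs further compression, it is then covered by smaller balls, and an angle count limits the number of repetitions. The proof of Theorem \ref{bars} also uses a version of Gromov's topological lemma. The closest earlier result to Theorem \ref{structure} is Yamaguchi's theorem on essential coverings (\cite{Y}), which arranges a bounded number of balls in a tree by a compactness argument. See also \cite{LS} for Betti numbers of Alexandrov spaces and \cite{F} for an application of essential coverings to extremal subsets. The compressions in \cite{G2} and \cite{Y} are isotopies supplied by critical point theory. They come with no bound on how much they stretch a loop, and so they say nothing about scales.

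Lipschitz deformations by gradient flows of distance functions appear in the work of Kapovitch--Petrunin--Tuschmann (\cite{KPT}) and Mitsuishi--Yamaguchi (\cite{MY}), and uniform Lipschitz contractions are constructed for noncollapsed spaces in \cite{FMY}. What we add is a notion of compressibility that yields uniform Lipschitz control under arbitrary collapse. We allow only flows built from the distances to points that were found at \emph{earlier, much larger} scales. These functions are almost concave on the current ball. The Lipschitz losses of the successive compressions therefore form a geometric series, however many compressions are needed.

We do not obtain the optimal constant in Theorem \ref{main}. Example \ref{code} shows that it grows at least exponentially in $n$. It would be interesting to know whether the number of \emph{distinct} critical values of a nonnegatively curved $n$-manifold is bounded by a polynomial in $n$.

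\section{Basic Comparison and Homotopy Tools}

We write $B(p,\rho)$ for the open ball, and $aB:=B(p,a\rho)$ when $B=B(p,\rho)$. A ball of radius $0$ is its center. A \emph{$\delta$-net} in a set $Y$ is a maximal subset of $Y$ whose points have mutual distances at least $\delta$. Each point of $Y$ is then at distance less than $\delta$ from the net. We may and do assume $D\geq 1$.

We use three standard facts about $X\in\mathcal{A}(n,D)$. The first two are in \cite{BGP} and \cite[Chapter 10]{BBI}. The third is in \cite[Sections 1 and 2]{P}; see also \cite{AKP}.

\begin{enumerate}
\item[(A1)] There is $c_0=c_0(D)\geq 1$ such that for $0<\delta\leq R$, a closed ball of radius $R$ contains at most $(c_0R/\delta)^n$ points with mutual distances at least $\delta$. This follows from the Bishop--Gromov inequality.

\item[(A2)] The angle between two geodesics $pq$ and $pq'$ is at least the comparison angle at $p$ in the hyperbolic plane. The space of directions at $p$ admits a distance nondecreasing map into the unit sphere of $\mathbb{R}^n$.

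\item[(A3)] Let $Q\subset X$ be finite and nonempty, and let $f=\min_{q\in Q}(d(q,\cdot)-a_q)$ for some constants $a_q$. Let $U$ be an open set at distance at least $R$ from $Q$, where $0<R\leq 1$. Then $f$ is $1$-Lipschitz, and it is $\kappa$-concave in $U$ for $\kappa:=2/R\geq\coth R$. Each point of $U$ is the start of a unique gradient curve of $f$. This curve has speed at most $1$ and continues as long as it stays in a compact subset of $U$. If $\alpha,\beta$ are gradient curves, $y\in U$ and $\ell(u):=d(\alpha(u),y)>0$, then
\begin{align}
\frac{d^+\ell}{du}&\leq-\frac{f(y)-f(\alpha(u))}{\ell}+\frac{\kappa\ell}{2},\label{approach}\\
d(\alpha(u),\beta(u))&\leq e^{\kappa u}\,d(\alpha(0),\beta(0)).\label{contract}
\end{align}
Here $d^+$ is the upper right derivative, and the geodesics from $\alpha$ to $y$, respectively from $\alpha$ to $\beta$, are assumed to lie in $U$.
\end{enumerate}

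An \emph{$\varepsilon$-subdivision} of a loop is the closed chain of division points of a partition into arcs of diameter less than $\varepsilon$. Any two $\varepsilon$-subdivisions are $\varepsilon$-homotopic, via a common refinement. We therefore apply the terms ``$\varepsilon$-null'' and ``freely $\varepsilon$-homotopic'' to loops as well as to chains. A loop of length less than $3\varepsilon$ is $\varepsilon$-null, since it has an $\varepsilon$-subdivision into three arcs. So is any loop of diameter less than $\varepsilon$. The next two lemmas are variants of facts in \cite{PW} and \cite{PW2}.

\begin{lemma}
\label{ladder}Let $\alpha=\{x_0,\dots,x_m=x_0\}$ and $\beta=\{y_0,\dots,y_m=y_0\}$ be $\frac{\varepsilon}{2}$-chains with $d(x_j,y_j)<\frac{\varepsilon}{2}$ for all $j$. Then $\alpha$ and $\beta$ are freely $\varepsilon$-homotopic. Consequently, freely homotopic loops are freely $\varepsilon$-homotopic for every $\varepsilon>0$.
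\end{lemma}

\begin{proof}
Let $\zeta_j:=\{x_0,\dots,x_j,y_j,\dots,y_m,x_m\}$. Then $\zeta_0$ is a conjugate of $\beta$, and $\zeta_m$ is $\varepsilon$-homotopic to $\alpha$. We pass from $\zeta_j$ to $\zeta_{j+1}$ by inserting $x_{j+1}$ after $x_j$, which is allowed because $d(x_{j+1},y_j)<\varepsilon$, and then deleting $y_j$. For the last statement, sample a free homotopy on a fine grid.
\end{proof}

\begin{lemma}
\label{chord}Let $X$ be a geodesic space, and let $H_\varepsilon\subset\pi_1(X)$ be the normal subgroup generated by the loops of length less than $3\varepsilon$, joined to the basepoint by arbitrary paths. If two rectifiable loops are freely $\varepsilon$-homotopic, then they determine the same conjugacy class in $\pi_1(X)/H_\varepsilon$.
\end{lemma}

\begin{proof}
Turn an $\varepsilon$-chain into a path by joining consecutive points by geodesics. A different choice of geodesics changes the path by loops of length less than $2\varepsilon$. Inserting or deleting a point changes it by a triangle of perimeter less than $3\varepsilon$. Finally, if a rectifiable loop is subdivided into arcs of length less than $\varepsilon$, it differs from the resulting path by loops of length less than $2\varepsilon$.
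\end{proof}

\section{Frames and Cores}

In this section $X\in\mathcal{A}(n,D)$ is fixed, and
\begin{equation*}
\tau:=\frac{1}{6n},\qquad 0<\eta\leq\frac{\tau}{100},\qquad\rho_0:=\frac14\min\{\diam X,1\}.
\end{equation*}
The number $\eta$ will be chosen in each application.

\begin{definition}
Let $B=B(p,\rho)$ with $0<\rho\leq\rho_0$. A \emph{$k$-frame} for $B$, where $k\geq 0$, is a sequence $q_1,\dots,q_k$ in $X$ such that for every $z\in 10B$:
\begin{enumerate}
\item[(F1)] $\rho/\eta\leq d(z,q_i)\leq 1$ for all $i$;
\item[(F2)] $d(z,q_j)\leq\tau\,d(z,q_i)$ and $d(q_i,q_j)\geq d(z,q_i)-2\tau\,d(z,q_j)$ whenever $i<j$.
\end{enumerate}
\end{definition}

Every ball of radius at most $\rho_0$ has the empty frame. A frame for $B$ is also a frame for any ball $B'$ of smaller radius with $10B'\subset 10B$.

\begin{lemma}
\label{depth}If a ball has a $k$-frame then $k<4n$.
\end{lemma}

\begin{proof}
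Let $p$ be the center. For $i<j$ put $a=d(p,q_i)$ and $b=d(p,q_j)$. By (F2) and the convexity of $\cosh$,
\begin{equation*}
\cosh d(q_i,q_j)\geq\cosh(a-2\tau b)\geq\cosh a-2\tau b\sinh a.
\end{equation*}
Since $a\leq 1$, the cosine of the comparison angle at $p$ is therefore at most
\begin{equation*}
\coth a\,\frac{\cosh b-1}{\sinh b}+2\tau\frac{b}{\sinh b}\leq\frac{b}{a}+2\tau\leq 3\tau=\frac{1}{2n}.
\end{equation*}
By (A2) there are unit vectors $v_1,\dots,v_k\in\mathbb{R}^n$ whose inner products satisfy $g_{ij}\leq\sigma:=\frac{1}{2n}$ for $i\neq j$.

We finish with a standard estimate for spherical codes. The Gram matrix $(g_{ij})$ is positive semidefinite, with trace $k$ and rank at most $n$. Hence $\sum g_{ij}\geq 0$ and $\sum g_{ij}^2\geq k^2/n$. Also $(g_{ij}+1)(g_{ij}-\sigma)\leq 0$ for $i\neq j$. Thus
\begin{equation*}
2k(1-\sigma)\geq\sum_{i,j}(g_{ij}+1)(g_{ij}-\sigma)\geq\frac{k^2}{n}-\sigma k^2=\frac{k^2}{2n},
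\end{equation*}
which gives $k<4n$.
\end{proof}

The next proposition is the main geometric step. There is no lower bound on the ratio $\rho^*/\rho$ in it, and the Lipschitz constant does not depend on this ratio.

\begin{proposition}
\label{core}Suppose $B=B(p,\rho)$ has a $k$-frame. Then there are a ball $B^*=B(p^*,\rho^*)$, with $0\leq\rho^*\leq\rho$ and $10B^*\subset 10B$, and a homotopy $h_u:B\rightarrow 10B$, $0\leq u\leq T$, such that:
\begin{enumerate}
\item $h_0$ is the inclusion and $h_T(B)\subset B^*$;
\item each $h_u$ is $e^{144n\eta}$-Lipschitz, and each curve $u\mapsto h_u(x)$ is $1$-Lipschitz;
\item if $\rho^*>0$, then every ball with center in $B^*$ and positive radius at most $\eta\rho^*/8$ has a $(k+1)$-frame.
\end{enumerate}
\end{proposition}

We call $B^*$ a \emph{core} of $B$.

\medskip
\begin{proof}
Let $Q$ be the set of points of the frame. It stays fixed throughout the proof. Call a ball $B'$ of radius $\rho'\leq\rho$ \emph{compressible toward} a point $y\in 2B'$ if
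\begin{equation}
\min_{q\in Q}\bigl(d(q,x)-d(q,y)\bigr)\leq-\tau\,d(x,y)\quad\text{whenever }\ \frac{\rho'}{4}\leq d(x,y)\leq 3\rho'.\label{compress}
\end{equation}
The minimum over the empty set is $+\infty$. Since $\diam X\geq 4\rho'$, there is a point at distance $\rho'$ from any given $y$. So no ball is compressible when $Q$ is empty.

Put $B_0:=B$ and $\varrho_j:=2^{-j}\rho$. If $B_j=B(p_j,\varrho_j)$ is compressible toward some point, choose such a point $p_{j+1}\in 2B_j$ and put $B_{j+1}:=B(p_{j+1},\varrho_{j+1})$. Otherwise stop. We have $10B_{j+1}\subset 7B_j$, so all the balls $10B_j$ lie in $10B$.

Suppose $B_{j+1}$ is defined. Put $y:=p_{j+1}$ and consider the gradient flow of
\begin{equation*}
f_j:=\min_{q\in Q}\bigl(d(q,\cdot)-d(q,y)\bigr).
\end{equation*}
By (F1) we may apply (A3) with $U=10B$ and $\kappa=2\eta/\rho$. It is essential that $\kappa$ does not depend on $j$. Any geodesic joining two points within distance $3\varrho_j$ of $y$ lies in $8B_j\subset U$.

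Let $\alpha$ be a gradient curve starting in $B_j$, and let $\ell(u):=d(\alpha(u),y)$, so that $\ell(0)<3\varrho_j$. Since $f_j(y)=0$, inequalities (\ref{approach}) and (\ref{compress}) give
\begin{equation*}
\frac{d^+\ell}{du}\leq-\tau+3\eta\leq-\frac{\tau}{2}\quad\text{whenever }\ \frac{\varrho_j}{4}\leq\ell\leq 3\varrho_j.
\end{equation*}
Hence $\alpha$ is defined for all $u\geq 0$, and $\ell(u)\leq\max\{\varrho_j/4,\ \ell(0)-\tau u/2\}$. At time $T_j:=6\varrho_j/\tau=36n\varrho_j$ the flow has therefore carried $B_j$ into $B_{j+1}$. By (\ref{contract}), it is $e^{\kappa T_j}$-Lipschitz on $B_j$ at all times up to $T_j$.

Let $h_u$ be the result of running these flows one after another. The total time is $T=\sum T_j\leq 72n\rho$, so every $h_u$ has Lipschitz constant at most $e^{\kappa T}\leq e^{144n\eta}$. If the process never stops, the centers $p_j$ converge to a point $p^*\in 5B$. The homotopy then extends continuously to $u=T$ by the constant map to $p^*$, and we put $\rho^*:=0$. If the process stops, let $B^*$ be the last ball. This proves the first two statements.

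For the third, let $\rho^*>0$, $y\in B^*$ and $0<\rho'\leq\eta\rho^*/8$. As $B^*$ is not compressible toward $y$, there is a point $x$ with
\begin{equation*}
\frac{\rho^*}{4}\leq d(x,y)\leq 3\rho^*\quad\text{and}\quad d(q,x)>d(q,y)-\tau\,d(x,y)\ \text{ for all }q\in Q.
\end{equation*}
We claim that $q_1,\dots,q_k,x$ is a frame for $B(y,\rho')$. Since $B(y,10\rho')\subset 10B$, only the conditions involving $x$ need checking.

Let $z\in B(y,10\rho')$. Then $d(y,z)\leq 2\eta\rho^*$, so
\begin{equation*}
\frac{\rho'}{\eta}\leq\frac{\rho^*}{8}\leq d(z,x)\leq 4\rho^*\leq 1.
\end{equation*}
This is (F1). For $q\in Q$ we have $d(z,x)\leq 4\rho\leq 4\eta\,d(z,q)\leq\tau\,d(z,q)$. Finally,
\begin{equation*}
d(q,x)>d(z,q)-\tau\,d(z,x)-(1+\tau)\,d(y,z),
\end{equation*}
and $(1+\tau)\,d(y,z)\leq 4\eta\rho^*\leq 32\eta\,d(z,x)\leq\tau\,d(z,x)$. This proves (F2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
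Take $\eta:=\theta/(1200n^2)$. We construct a tree of balls.

Its root is $X$, which we regard as a closed ball of radius $\diam X$ and as its own core. The children of the root are the balls of radius $\rho_0$ centered at the points of a $\rho_0/2$-net in $X$, each with the empty frame. Given a ball in the tree with a $k$-frame, choose a core $B^*$. If $\rho^*=0$, the ball has no children. Otherwise put $\rho':=\eta\rho^*/8$, and let its children be the balls of radius $\rho'$ centered at the points of a $\rho'/2$-net in $B^*$. By Proposition \ref{core} these have $(k+1)$-frames.

A ball in generation $g\geq 1$ has a $(g-1)$-frame, so $g\leq 4n$ by Lemma \ref{depth}. By (A1), each ball has at most $(cn^2/\theta)^n$ children. Let $B_1,\dots,B_N$ be the closed balls with the same centers and radii as all the cores, including that of the root. Then
\begin{equation*}
N\leq(4n+1)\left(\frac{cn^2}{\theta}\right)^{4n^2}\leq\left(\frac{cn}{\theta}\right)^{9n^2}.
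\end{equation*}

Now let $S$ be nonempty with $\diam S\leq r$. We move $S$ down the tree, starting at the root. Any composition of at most $4n$ of the maps in Proposition \ref{core} has Lipschitz constant at most $e^{576n^2\eta}\leq 1+\theta\leq 2$. So at each stage the image $S'$ of $S$ has diameter at most $2r$ and lies in the core of some ball of the tree.

If that ball has children of radius $\rho'>4r$, then $S'$ is contained in one of them. We apply the homotopy of that child, which carries $S'$ into the child's core, and continue. Otherwise we stop. When we stop, there are three possibilities:
\begin{itemize}
\item the core has radius $0$;
\item the core is not the root and has radius $8\rho'/\eta\leq 32r/\eta$;
\item the core is the root and has radius $\diam X\leq 4D\rho_0\leq 16Dr$.
\end{itemize}
So we may take $K:=\max\{32/\eta,16D\}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{base}]
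We may assume $\theta\leq 1$. Apply Theorem \ref{structure} with $\theta/3$ in place of $\theta$. Let $P$ be the union of a $\frac{\theta\rho_i}{3K}$-net in each $B_i$ of positive radius and the centers of the $B_i$ of radius $0$. Its cardinality is bounded by (A1).

A loop of length $L$ is freely homotopic to a loop of length at most $(1+\frac{\theta}{3})L$ in some $B_i$ with $\rho_i\leq KL$. The starting point of the new loop is within $\theta L/3$ of $P$. Conjugate the loop by a shortest geodesic to $P$.
\end{proof}

\section{Counting Essential Circles}

Theorem \ref{structure} confines the essential circles to boundedly many places and scales. At each of them we can count chains by the ball-labelling argument of \cite{PW}.

\medskip
\begin{proof}[Proof of Theorem \ref{main}]
Apply Theorem \ref{structure} with $\theta=1$. Let $\gamma:[0,1]\rightarrow X$ be an essential $\varepsilon$-circle, parameterized with constant speed $3\varepsilon$. Its image has diameter at most $2\varepsilon$. So $\gamma$ is freely homotopic to a $6\varepsilon$-Lipschitz loop $\gamma'$ in some $B_i$ with $\rho_i\leq 2K\varepsilon$. By Lemma \ref{ladder}, $\gamma'$ is not $\varepsilon$-null, so its diameter is at least $\varepsilon$. Therefore
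\begin{equation*}
\frac{\rho_i}{2K}\leq\varepsilon\leq 2\rho_i.
\end{equation*}
It follows that $a\leq\varepsilon<2a$ for one of the numbers $a=2^j\rho_i/(2K)$, where $j$ is an integer with $0\leq j\leq\log_2(4K)$. There are at most $4KN$ possible pairs $(i,a)$.

For each such pair fix an $\frac{a}{4}$-net in $B_i$. Since $\rho_i\leq 2Ka$, it has at most $(8c_0K)^n$ points. The points $x_l:=\gamma'(l/25)$, $0\leq l\leq 25$, form an $\frac{a}{2}$-subdivision of $\gamma'$. For each $l<25$ choose a point of the net at distance less than $\frac{a}{4}$ from $x_l$. Call the pair $(i,a)$, together with this list of $25$ points, the \emph{label} of $\gamma$. Since $n\geq 2$, the number of labels is at most
\begin{equation*}
4KN(8c_0K)^{25n}\leq(cn)^{9n^2+2+50n}\leq(cn)^{35n^2}.
\end{equation*}

Suppose that an essential $\varepsilon_1$-circle $\gamma_1$ and an essential $\varepsilon_2$-circle $\gamma_2$ have the same label, with $\varepsilon_1\leq\varepsilon_2$. Corresponding points of the two subdivisions are at distance less than $\frac{a}{2}$. By Lemma \ref{ladder}, $\gamma_1$ and $\gamma_2$ are freely $a$-homotopic, and hence freely $\varepsilon_2$-homotopic. If $\varepsilon_1<\varepsilon_2$, then $\gamma_1$ has length less than $3\varepsilon_2$ and is $\varepsilon_2$-null. Then $\gamma_2$ is $\varepsilon_2$-null as well, a contradiction. So $\varepsilon_1=\varepsilon_2$ and the two circles are equivalent.

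Thus the sum of the multiplicities of all the critical values is at most the number of labels.
\end{proof}

\begin{proof}[Proof of Corollary \ref{kiss}]
Let $3\varepsilon$ be the length of a shortest non-contractible loop. Then the subgroup $H_\varepsilon$ of Lemma \ref{chord} is trivial. By that lemma, each shortest non-contractible loop is an essential $\varepsilon$-circle, and two equivalent ones are freely homotopic up to orientation. Now apply Theorem \ref{main}.
\end{proof}

\begin{example}
\label{code}Let $C\subset\mathbb{Z}_2^m$ be a binary linear code. It acts freely on the product $(S^2)^m$ of unit spheres, with $w\in C$ acting by the antipodal map on the factors where $w$ is nonzero. The quotient is a nonnegatively curved $2m$-manifold with fundamental group $C$. The shortest loops in the class $w$ have length $\pi\sqrt{|w|}$, where $|w|$ is the number of nonzero entries of $w$. Every class is its own inverse. So by the preceding proof, the multiplicity of one critical value is at least the number of nonzero words of minimum weight. Ashikhmin, Barg and Vl\u{a}du\c{t} (\cite{ABV}) constructed codes of arbitrarily large length $m$ for which this number is at least $e^{\beta m}$, with $\beta>0$ fixed. Hence no subexponential function of $n$ can serve as the bound in Theorem \ref{main}.
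\end{example}

The proof of Theorem \ref{ricci} places independent short loops near many different orbits of a torus action.

\medskip
\begin{proof}[Proof of Theorem \ref{ricci}]
We may assume $m\geq 4$. By \cite{CFO}, the connected sum $Y$ of $m-3$ copies of $S^2\times S^3$ carries a toric Sasaki--Einstein metric. In particular, $Y$ is simply connected, has positive Ricci curvature, and has an effective isometric action of $T^3$.

We recall the structure of such actions from \cite{L1} and \cite{L2}. The moment cone is a strictly convex polyhedral cone in $\mathbb{R}^3$ with $b_2(Y)+3=m$ facets, and hence with $m$ extreme rays. The isotropy group of a point is the subtorus whose Lie algebra annihilates the smallest face containing the image of that point. So there are distinct $2$-tori $T_1,\dots,T_m\subset T^3$ such that an element of $T^3$ has a fixed point in $Y$ if and only if it lies in some $T_j$.

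For a prime $p$, the torus $T_j$ contains $p^2$ elements of order dividing $p$. Each one-dimensional group $T_i\cap T_j$, $i\neq j$, contains only $O(p)$ such elements. We may therefore choose primes $p_1<\dots<p_m$ and elements $g_j\in T_j$ of order $p_j$ such that $g_j\notin T_i$ for $i\neq j$. The group $A$ generated by the $g_j$ is cyclic of order $p_1\cdots p_m$. Each subgroup of $A$ is generated by the $g_j$ it contains, so $A\cap T_j=\langle g_j\rangle$. Since $A$ is finite, there is $\mu>0$ such that each element of $A$ outside $\bigcup_j\langle g_j\rangle$ moves every point of $Y$ by at least $\mu$.

Identify $A$ with a group of roots of unity, acting by scalar multiplication on the sphere $S^3(s)\subset\mathbb{C}^2$ of radius $s<\mu/\pi$. The diagonal action on $Y\times S^3(s)$ is free. The quotient $M$ is a closed $8$-manifold with positive Ricci curvature and $\pi_1(M)=A$.

The minimal length of a loop in a class $g\in A$ is the minimal displacement of $g$ on $Y\times S^3(s)$. For $g\notin\bigcup_j\langle g_j\rangle$ it is at least $\mu$. Its smallest value on the nontrivial elements of $\langle g_j\rangle$ is $\ell_j:=2\pi s/p_j<\mu$. So for $\varepsilon=\ell_j/3$, the group $H_\varepsilon$ is contained in $\langle g_{j+1},\dots,g_m\rangle$, which meets $\langle g_j\rangle$ trivially. By Lemma \ref{chord}, a loop of length $\ell_j$ in a nontrivial class of $\langle g_j\rangle$ is not $\varepsilon$-null. It is therefore an essential $\varepsilon$-circle. Hence $\ell_1/3,\dots,\ell_m/3$ are distinct homotopy critical values of $M$.
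\end{proof}

\begin{remark}
The proof of Theorem \ref{main} used only Theorem \ref{structure} and (A1), and (A1) holds under a lower Ricci curvature bound. So Theorem \ref{structure} also fails for manifolds of positive Ricci curvature, whatever functions of $n$ are allowed for $N$ and $K$.
\end{remark}

\section{Vietoris--Rips Complexes}

To prove Theorem \ref{bars} we treat all scales at once, by replacing vector spaces with modules over $\mathbb{F}[t]$. For such a module $G$, let $\rk G$ be the supremum, over the finitely generated submodules of $G$, of the minimal number of generators. The rank of a homomorphism is the rank of its image. Since $\mathbb{F}[t]$ is a principal ideal domain, we have the following:
\begin{itemize}
\item a module generated by $m$ elements has rank at most $m$;
\item rank does not increase on passing to a submodule or a quotient;
\item $\rk G\leq\rk G'+\rk(G/G')$ for every submodule $G'\subset G$.
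\end{itemize}
In particular, the rank of a sum of two submodules is at most the sum of their ranks.

Fix an integer $q_0\geq 0$ and numbers $1<\lambda\leq 2$ and $r_0>0$. Put $r_j:=\lambda^jr_0$, and take
\begin{equation*}
\eta:=\min\left\{\frac{\tau}{100},\frac{\log\lambda}{144n}\right\},
\end{equation*}
so that the maps in Proposition \ref{core} are $\lambda$-Lipschitz. For $U\subset X$ put
\begin{equation*}
\bC(U):=\bigoplus_{j\geq 0}C_*(V_{r_j}(U);\mathbb{F}),
\end{equation*}
where $V_r(U)$ is formed using the metric of $X$. This is a complex of graded $\mathbb{F}[t]$-modules, with $t$ acting by the inclusions $V_{r_j}\subset V_{r_{j+1}}$. Denote its homology by $\bH_q(U)$, and write $\iota$ for any map induced by an inclusion of subsets.

We will use repeatedly that contiguous simplicial maps induce the same map in homology. For example, let $Z$ be a $\delta$-net in $U$, and choose $\pi:U\rightarrow Z$ moving points by less than $\delta$. If $\sigma$ is a simplex of $V_r(U)$, then $\diam(\sigma\cup\pi\sigma)<r+2\delta$. Hence, for $r'\geq r+2\delta$,
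\begin{equation}
H_q(V_r(U))\rightarrow H_q(V_{r'}(U))\ \text{ factors through }\ H_q(V_{r'}(Z)).\label{net}
\end{equation}

Define integers $s_0:=1$ and $s_{m+1}:=(q_0+1)s_m+2$. They do not depend on $\lambda$. We will prove the following statement by induction on $m=0,\dots,4n$.

\begin{quote}
$(\mathrm{P}_m)$ There is $C_m$, depending only on $n,D,q_0,\lambda$, such that for every $q\leq q_0$ and every ball $B$ with a $(4n-m)$-frame, the map $t^{s_m}\iota:\bH_q(B)\rightarrow\bH_q(10B)$ has rank at most $C_m$.
\end{quote}

The first lemma adapts the topological lemma of \cite{G2}.

\begin{lemma}
\label{cover}Assume $(\mathrm{P}_m)$. Let $Y\subset X$ be contained in a closed ball of radius $R$, and let $0<\rho'\leq\min\{R,\rho_0\}$. Suppose that every ball with center in $Y$ and positive radius at most $\rho'$ has a $(4n-m)$-frame. Suppose also that $Y'$ contains $B(y,12\rho')$ for all $y\in Y$. Then for $q\leq q_0$ the rank of
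\begin{equation*}
t^{(q_0+1)s_m}\iota:\bH_q(Y)\rightarrow\bH_q(Y')
\end{equation*}
is bounded in terms of $n,D,q_0,\lambda$ and $R/\rho'$.
\end{lemma}

\begin{proof}
Put $\delta:=\frac12\,12^{-q_0}\rho'$. Let $G_-\subset\bH_q(Y)$ be the submodule generated by the summands with $r_j\leq\delta$, and $G_+$ the submodule generated by those with $r_j>\delta$. Then $\bH_q(Y)=G_-+G_+$, and we bound the rank of the image of each part.

For $G_+$, let $Z$ be a $\frac12(\lambda-1)\delta$-net in $Y$. By (\ref{net}), $tG_+$ lies in the image of $\bH_q(Z)$. The module of $q$-chains in $\bC(Z)$ is generated by at most one element for each $(q+1)$-element subset of $Z$. So $\rk(tG_+)\leq|Z|^{q+1}$, which is bounded by (A1).

For $G_-$, let $y_1,\dots,y_\nu$ be a $\delta$-net in $Y$. The number $\nu$ is bounded by (A1). For $0\leq l\leq q_0+1$ and a nonempty set $I$ of indices, put
\begin{equation*}
U_i^l:=B(y_i,2\cdot 12^l\delta)\subset Y',\qquad U_I^l:=\bigcap_{i\in I}U_i^l,\qquad\bW^l:=\sum_i\bC(U_i^l)\subset\bC(Y').
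\end{equation*}
If $r_j\leq\delta$, every simplex of $V_{r_j}(Y)$ lies in some $U_i^0$. So $\iota(G_-)$ is contained in the image of $H_q(\bW^0)$. Let $\varphi_l:=t^{s_m}\iota:\bW^l\rightarrow\bW^{l+1}$. It suffices to bound the rank of $\varphi_q\circ\dots\circ\varphi_0$ on $H_q(\bW^0)$.

If $l\leq q_0$, $U_I^l\neq\emptyset$ and $i\in I$, then the radius of $U_i^l$ is at most $\rho'$ and
\begin{equation*}
U_I^l\subset U_i^l\subset 10U_i^l\subset U_I^{l+1}.
\end{equation*}
By $(\mathrm{P}_m)$, the map $t^{s_m}\iota:\bH_b(U_I^l)\rightarrow\bH_b(U_I^{l+1})$ has rank at most $C_m$ for $b\leq q_0$.

Since $V_r(U)\cap V_r(U')=V_r(U\cap U')$, there is a Mayer--Vietoris spectral sequence of $\mathbb{F}[t]$-modules
\begin{equation*}
E^1_{a,b}=\bigoplus_{|I|=a+1}\bH_b(U_I^l)\ \Longrightarrow\ H_{a+b}(\bW^l),
\end{equation*}
natural with respect to the $\varphi_l$. It gives filtrations $0=F_{-1}\subset F_0\subset\dots\subset F_q=H_q(\bW^l)$ that are preserved by the $\varphi_l$. The image of the map induced by $\varphi_l$ on $F_a/F_{a-1}$ is a subquotient of the image of the map induced on $E^1_{a,q-a}$. Its rank is therefore at most $e:=\nu^{q_0+1}C_m$.

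Define $G^0:=H_q(\bW^0)$ and $G^{l+1}:=\varphi_l(G^l)\cap F_{q-l-1}\subset H_q(\bW^{l+1})$. Then $G^l\subset F_{q-l}$, and so $\rk(\varphi_l(G^l)/G^{l+1})\leq e$. Consequently
\begin{equation*}
\rk\,(\varphi_q\circ\dots\circ\varphi_l)(G^l)\leq e+\rk\,(\varphi_q\circ\dots\circ\varphi_{l+1})(G^{l+1}).
\end{equation*}
As $G^{q+1}=0$, the rank in question is at most $(q+1)e$.
\end{proof}

\begin{lemma}
\label{induct}The statement $(\mathrm{P}_m)$ holds for $0\leq m\leq 4n$.
\end{lemma}

\begin{proof}
By Lemma \ref{depth}, $(\mathrm{P}_0)$ is vacuously true. Assume $(\mathrm{P}_m)$ with $m<4n$, and let $B$ have a $(4n-m-1)$-frame. Take $B^*$ and $h_u$ from Proposition \ref{core}.

Each $h_u$ is $\lambda$-Lipschitz, so it maps $V_{r_j}(B)$ simplicially into $V_{r_{j+1}}(10B)$. If $|u-u'|\leq(\lambda^2-\lambda)r_0$ and $\sigma$ is a simplex of $V_{r_j}(B)$, then
\begin{equation*}
\diam(h_u\sigma\cup h_{u'}\sigma)<\lambda r_j+|u-u'|\leq r_{j+2}.
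\end{equation*}
So $h_u$ and $h_{u'}$ are contiguous as maps into $V_{r_{j+2}}(10B)$. Subdividing $[0,T]$, we find that $h_0$ and $h_T$ induce the same map into the homology of that complex. Thus $h_T$ induces a module homomorphism $h_*:\bH_q(B)\rightarrow\bH_q(B^*)$ of degree one, and
\begin{equation*}
t^2\iota=t\,\iota\circ h_*:\bH_q(B)\rightarrow\bH_q(10B).
\end{equation*}
It follows that $t^{s_{m+1}}\iota$ factors through
\begin{equation*}
t^{(q_0+1)s_m}\iota:\bH_q(B^*)\rightarrow\bH_q(10B^*).
\end{equation*}
If $B^*$ is a point, this map has rank at most $1$. Otherwise apply Lemma \ref{cover} with $Y=B^*$, $Y'=10B^*$, $R=\rho^*$ and $\rho'=\eta\rho^*/8$. The required frames exist by the third part of Proposition \ref{core}, and $R/\rho'=8/\eta$ depends only on $n$ and $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bars}]
We may assume $\theta\leq 1$. Call a bar \emph{long} if $d>(1+\theta)b$.

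We first bound the degree of a long bar. Such a bar contains both $r$ and $(1+\theta)r$ for some $r>0$. By (\ref{net}), if it has degree $q$ then $H_q(V_{(1+\theta)r}(Z))\neq 0$, where $Z$ is a $\frac{\theta r}{2}$-net in $X$. By (A1), a simplex of this complex has at most $(4c_0/\theta)^n$ vertices. So $q\leq q_0:=\lceil(4c_0/\theta)^n\rceil$.

With this $q_0$, put $s:=(q_0+1)s_{4n}$, and then choose $\lambda:=(1+\theta)^{1/(s+2)}$. Every ball of radius at most $\rho_0$ has the empty frame. So by Lemma \ref{induct} we may apply Lemma \ref{cover} with $m=4n$, $Y=Y'=X$, $R=\diam X$ and $\rho'=\rho_0$. Here $R/\rho'\leq 4D$. We obtain
\begin{equation}
\rk\bigl(t^s\bH_q(X)\bigr)\leq C\quad\text{for all }q\leq q_0,\label{final}
\end{equation}
where $C$ depends only on $n$, $D$ and $\theta$. In particular, $C$ is independent of $r_0$ and $\mathbb{F}$.

Now take any finite collection of long bars of degree $q$. If $r_0$ is small enough, each of them contains $s+1$ consecutive terms of the sequence $r_j$. This is clear if $b=0$. If $b\geq r_0$, the first $r_j$ exceeding $b$ satisfies $r_{j+s}\leq\lambda^{s+1}b<d$.

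Each bar in the collection therefore contributes a nonzero graded cyclic direct summand to $t^s\bH_q(X)$. A direct sum of $k$ such modules needs $k$ generators, as one sees by reducing modulo $t$. By (\ref{final}) the collection has at most $C$ members. Hence $X$ has at most $(q_0+1)C$ long bars.
\end{proof}

\end{document}
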